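\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\define}[1]{{\bfseries\itshape #1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ch}{\mathcal{C}}
\newcommand{\Fib}{\mathcal{F}}
\newcommand{\BK}{\mathbf{B}K}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\gr}{gr}
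\DeclareMathOperator{\vol}{vol}
\setlist[enumerate]{label=(\roman*), leftmargin=*, itemsep=2pt}

\title[The space of closed subgroups of $\R^n$]{The space of closed subgroups of $\R^n$ computes the $K$-theory of the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Ch(\R^n)$ denote the Chabauty space of closed subgroups of $\R^n$. We use contractive flows to show that $\Ch(\R^n)$ is $3$-connected, and that its homotopy groups in degrees below $n$ are the relative groups of the map from the algebraic $K$-theory of $\Z$ to real topological $K$-theory. In particular, its rational cohomology in these degrees is a polynomial ring on generators of degrees $4,6,8,\dots$, and the Kummer--Vandiver conjecture is equivalent to the vanishing of $\pi_{4m+1}(\Ch(\R^{4m+2}))$ for all $m\ge1$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

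\noindent Let $\Ch(\R^n)$ denote the set of closed subgroups of $\R^n$. Chabauty \cite{Cha50} gave it a compact metrizable topology (see Section~\ref{sec:chabauty}), in which it is a compactification of the space $\GL_n(\R)/\GL_n(\Z)$ of lattices of full rank. The space $\Ch(\R)$ is a closed interval, and Hubbard and Pourezza \cite{HP79} proved in 1979 that $\Ch(\R^2)$ is a $4$-sphere. Describing the topology of $\Ch(\R^n)$ for $n\ge3$ has been an open problem since then; see \cite{dlH08,Klo09}. The strongest general result we know of is due to Kloeckner \cite{Klo09}, who showed that $\Ch(\R^n)$ is stratified and simply connected. As far as we are aware, no higher homotopy group had been determined for any $n\ge3$.

Our description of these groups involves Quillen's groups $K_i(\Z)$. The inclusions $\GL_q(\Z)\subseteq\GL_q(\R)$ induce a map from the $K$-theory space of $\Z$ to $\Z\times BO$. Let $\Fib$ denote the homotopy fiber of its delooping (see Section~\ref{sec:Ktheory}), so that there is an exact sequence
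\begin{equation}\label{les}
\cdots\to K_i(\Z)\to\pi_i(\Z\times BO)\to\pi_i(\Fib)\to K_{i-1}(\Z)\to\pi_{i-1}(\Z\times BO)\to\cdots.
\end{equation}

Our main result identifies the homotopy type of $\Ch(\R^n)$ in all degrees below $n$:
\begin{theorem}\label{main}
For all $n\ge1$, the space $\Ch(\R^n)$ is $3$-connected, and there is an $n$-connected map $\Ch(\R^n)\to\Fib$. In particular, $\pi_i(\Ch(\R^n))\cong\pi_i(\Fib)$ for all $i<n$.
\end{theorem}

Known results on $K_*(\Z)$ make this explicit:
\begin{corollary}\label{explicit}
Let $4\le i<n$.
\begin{enumerate}
\item If $i\equiv0\pmod4$, there is an exact sequence $0\to\Z\to\pi_i(\Ch(\R^n))\to K_{i-1}(\Z)\to0$. If $i\equiv2,3\pmod8$, then $\pi_i(\Ch(\R^n))$ is a subgroup of index $2$ in $K_{i-1}(\Z)$. In all other cases $\pi_i(\Ch(\R^n))\cong K_{i-1}(\Z)$.
\item In degrees below $n$, the ring $H^*(\Ch(\R^n);\Q)$ agrees with a polynomial ring having one generator in each of the degrees $4,6,8,\dots$.
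\item The Kummer--Vandiver conjecture holds if and only if $\pi_{4m+1}(\Ch(\R^{4m+2}))=0$ for all $m\ge1$.
\end{enumerate}
\end{corollary}

For example, by the table of $K_*(\Z)$ in \cite[Section VI.10]{Wei13}, the groups $\pi_5$, $\pi_6$, $\pi_7$ and $\pi_{23}$ of $\Ch(\R^n)$ are $0$, $\Z$, $0$ and $\Z/691$ as soon as $n$ exceeds the degree.

We also obtain, for every $n$, a homeomorphism from $\Ch(\R^n)$ to the realization of an explicit simplicial space (Proposition~\ref{homeomorphism}). We do not compute the homotopy or homology of $\Ch(\R^n)$ in degrees $\ge n$ in general, and that part of the problem remains open. For $n=3$ we find all the rational Betti numbers in Section~\ref{sec:example}.

\subsection{Motivation}\label{sec:motivation}
The closed subgroups of any locally compact group form a compact space, which is the natural setting for taking limits of lattices. These spaces are hard to describe even for very small groups. Cases which have been worked out include $\R\times\Z$ \cite{Hae10} and the three-dimensional Heisenberg group \cite{BHK09}, and Cornulier \cite{Cor11} studied dimension and connectedness for abelian groups. The groups $\R^n$ are the basic family of examples. Corollary~\ref{explicit} accounts for their difficulty, since their homotopy groups encode an old question about cyclotomic fields.

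A second motivation is the search for geometric models of algebraic $K$-theory. Clausen and \O rsnes Jansen \cite{CJ24} showed that the reductive Borel--Serre compactification leads to such a model. Theorem~\ref{main} shows that Chabauty's compactification gives one too, with no plus construction or group completion.

\subsection{Proof technique}\label{sec:technique}
Galashin, Karp, and Lam \cite{GKL22} used \emph{contractive flows} to prove that certain totally nonnegative spaces are balls. Evens and Karp \cite{EK26} extended the method to flows whose attractor lies on the boundary. Their idea is that the flow reduces the topology of the whole space to the local topology at the attractor, which one then determines separately.

Steps (1) and (2) below make a similar reduction for the flow $\Gamma\mapsto e^t\Gamma$ on $\Ch(\R^n)$. It carries every subgroup to its identity component, so its attractors are linear subspaces, and these lie on the boundary of the space of full lattices. In contrast to \cite{EK26}, there is a whole family of attractors, and the space is singular there. The proof has three steps.
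\begin{enumerate}[label=(\arabic*), leftmargin=36pt, itemsep=4pt]
\item We show that the cohomology of a space assembled from basins of attraction is controlled by the links of the attractors (Lemma~\ref{gluing}).
\item We study the link of the zero subgroup in $\Ch(\R^k)$, and show that it is acyclic through degree $k-2$ (Proposition~\ref{link_acyclic}). In this range the attractor therefore has the local homology of a boundary point of a ball. It follows that $\Ch(\R^n)\to\Ch(\R^{n+1})$ is $n$-connected.
\item We identify the limit as $n\to\infty$ with $\Fib$ (Proposition~\ref{stable}).
\end{enumerate}
Steps (2) and (3) both use a second flow, which contracts the space of lattices onto the semistable ones. It allows us to replace $\Ch(\R^n)$ by a version of Waldhausen's $S_\bullet$-construction.

\begin{remark}\label{credit}
Several ingredients come from elsewhere. The conical structure of $\Ch(\R^n)$ at the zero subgroup is used in \cite{HP79,Klo09}. The second flow is a version of Grayson's retraction \cite{Gra84}. Using slopes as simplicial coordinates is modeled on the use of eigenvalues in Harris's proof of Bott periodicity \cite{Har80}, and step (2) uses Quillen's rank filtration \cite{Qui73}. Clausen \cite{Cla17} identified the $K$-theory of the \emph{category} of locally compact abelian groups with the cofiber of $K(\Z)\to K(\R)$, where $\R$ is discrete. That theorem has the same flavor as ours, but we do not use it. We know of no earlier link between the Chabauty topology and $K$-theory.
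\end{remark}

\subsection{Outline of the paper}
Section~\ref{sec:background} collects the results we quote. Section~\ref{sec:flows} contains the general lemmas on contractive flows. In Section~\ref{sec:main} we construct the two flows and carry out steps (2) and (3). Theorem~\ref{main} and Corollary~\ref{explicit} are proved in Section~\ref{sec:proof}.

\subsection*{AI usage}
This paper was written by an AI system.

\section{Background}\label{sec:background}

\noindent Throughout, $V$ is a finite-dimensional Euclidean space. For subspaces $V'\subseteq V''$, we identify $V''/V'$ with the orthogonal complement of $V'$ in $V''$. A map is \define{$n$-connected} if it is bijective on $\pi_i$ for $i<n$ and surjective on $\pi_n$.

\subsection{Closed subgroups}\label{sec:chabauty}
Let $\Ch(V)$ be the set of closed subgroups of $V$. In the \define{Chabauty topology}, $\Gamma_m\to\Gamma$ if every point of $\Gamma$ is a limit of points $x_m\in\Gamma_m$, and every accumulation point of a sequence $x_m\in\Gamma_m$ lies in $\Gamma$. This topology is compact and metrizable, $\GL(V)$ acts continuously, and the product map $\Ch(V)\times\Ch(V')\to\Ch(V\oplus V')$ is continuous. The map $s\mapsto s\Z$ extends to a homeomorphism $[0,\infty]\to\Ch(\R)$, with $0\mapsto\R$ and $\infty\mapsto\{0\}$.

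A \define{lattice} is a discrete subgroup of any rank. It is \define{full} if it spans the ambient space. For $\Gamma\in\Ch(V)$, the identity component $\Gamma^0$ is a subspace, and $\Gamma/\Gamma^0$ is a lattice in $V/\Gamma^0$.

\begin{theorem}[\cite{HP79,Klo09}]\label{known}
The space $\Ch(\R^2)$ is homeomorphic to $S^4$, and $\Ch(\R^n)$ is simply connected for all $n$.\qed
\end{theorem}

\subsection{Semistable lattices}
Let $\vol(\Lambda)$ be the covolume of a lattice $\Lambda$ in its span, with $\vol(0)=1$. A subgroup $\Lambda'\subseteq\Lambda$ is \define{primitive} if $\Lambda/\Lambda'$ is torsion-free. We then view $\Lambda/\Lambda'$ as a lattice by projecting orthogonally to $\Lambda'$, so that $\vol(\Lambda)=\vol(\Lambda')\vol(\Lambda/\Lambda')$.

The \define{slope} of $\Lambda\neq0$ is $\log\vol(\Lambda)/\operatorname{rank}(\Lambda)$. Replacing $\Lambda$ by $e^t\Lambda$ adds $t$ to it. We call $\Lambda$ \define{semistable} if no nonzero subgroup has smaller slope. We call $\Lambda$ \define{balanced} if $\vol(\Lambda)=1$ and $\vol(M)\ge1$ for all subgroups $M$, that is, if $\Lambda$ is zero or semistable of slope $0$. By Mahler's criterion, the balanced full lattices in $V$ form a compact subset of $\GL(V)/\GL_{\dim V}(\Z)$.

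\begin{theorem}[Stuhler \cite{Stu76}, Grayson {\cite[Section 1]{Gra84}}]\label{HN}
Every lattice $\Lambda$ has a unique chain of primitive subgroups $0=\Lambda_0\subsetneq\cdots\subsetneq\Lambda_r=\Lambda$ such that the quotients $\Lambda_i/\Lambda_{i-1}$ are semistable with strictly increasing slopes.\qed
\end{theorem}

\begin{lemma}\label{extension}
If $\Lambda'\subseteq\Lambda$ is primitive and both $\Lambda'$ and $\Lambda/\Lambda'$ are balanced, then $\Lambda$ is balanced.
\end{lemma}

\begin{proof}
We have $\vol(\Lambda)=1$. Given $M\subseteq\Lambda$, let $M'=M\cap\Lambda'$ and let $M''$ be the image of $M$ in $\Lambda/\Lambda'$. An orthogonal projection maps $M/M'$ isomorphically onto $M''$. Hence $\vol(M)=\vol(M')\vol(M/M')\ge\vol(M')\vol(M'')\ge1$.
\end{proof}

\subsection{Simplicial spaces}
We work with compactly generated spaces. For a simplicial space $Z_\bullet$, let $|Z_\bullet|$ be its realization and $\|Z_\bullet\|$ its fat realization, in which the degeneracies are ignored. We call $Z_\bullet$ \define{good} if its degeneracies are closed cofibrations.

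\begin{theorem}[Segal {\cite[Propositions 1.6 and A.1]{Seg74}}; see also {\cite[Section 2]{ERW19}}]\label{segal}
Let $Z_\bullet\to Z'_\bullet$ be a map of simplicial spaces.
\begin{enumerate}
\item If each $Z_r\to Z'_r$ is a (weak) homotopy equivalence, then so is $\|Z_\bullet\|\to\|Z'_\bullet\|$. If each $Z_r$ has the homotopy type of a CW complex, then so does $\|Z_\bullet\|$.
\item If $Z_\bullet$ is good, then $\|Z_\bullet\|\to|Z_\bullet|$ is a homotopy equivalence.
\item Suppose that every face map induces weak equivalences from the homotopy fibers of $Z_r\to Z'_r$ to those of $Z_{r-1}\to Z'_{r-1}$. Then the homotopy fibers of $Z_0\to Z'_0$ map to those of $\|Z_\bullet\|\to\|Z'_\bullet\|$ by weak equivalences.\qed
\end{enumerate}
\end{theorem}

\subsection{\texorpdfstring{$K$}{K}-theory}\label{sec:Ktheory}
Let $R$ be $\Z$ or $\R$. Following Waldhausen \cite[Section 1.3]{Wal85}, let $\mathcal S_r(R)$ be the groupoid of commutative diagrams $\lambda=(\lambda_{ij})_{0\le i\le j\le r}$ of modules of the form $R^q$, with $\lambda_{ii}=0$ and exact sequences
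\[
0\to\lambda_{ij}\to\lambda_{il}\to\lambda_{jl}\to0\qquad(i\le j\le l).
\]
The isomorphism class of $\lambda$ is determined by the ranks of the modules $\lambda_{i-1,i}$, and $\Aut(\lambda)$ is the group of automorphisms of $\lambda_{0r}$ preserving every $\lambda_{0i}$. For $R=\R$ we give the morphism sets their usual topology; the set of objects is always discrete. Reindexing makes $\mathcal S_\bullet(R)$ a simplicial groupoid. We put
\[
\BK(R):=\|B\mathcal S_\bullet(R)\|,
\]
where $B$ denotes the fat realization of the nerve. This space is connected. Its loop space is Quillen's $K$-theory space for $R=\Z$ \cite[Section 1.9]{Wal85}, and is $\Z\times BO$ for $R=\R$ \cite[Section 4]{Seg74}. We define $\Fib$ to be the homotopy fiber of the map $\BK(\Z)\to\BK(\R)$ given by tensoring with $\R$.

Recall that for $i>0$, the group $\pi_i(BO)$ is $\Z$ if $i\equiv0\pmod4$, is $\Z/2$ if $i\equiv1,2\pmod8$, and is zero otherwise. The following facts are needed only for Corollary~\ref{explicit}.

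\begin{theorem}\label{Kfacts}
Let $i>0$.
\begin{enumerate}
\item \textup{(Quillen \cite{Qui73}, Borel \cite{Bor74})} The group $K_i(\Z)$ is finitely generated. It has rank $1$ if $i\in\{5,9,13,\dots\}$ and is finite otherwise.
\item \textup{(Adams \cite[Theorem 1.2]{Ada66})} If $i\equiv1,2\pmod8$, the composite $\pi_i^s\to K_i(\Z)\to\pi_i(BO)$ induced by permutation matrices is surjective.
\item \textup{(\cite{Kur92}, \cite[Section VI.10]{Wei13})} The Kummer--Vandiver conjecture holds if and only if $K_{4m}(\Z)=0$ for all $m\ge1$.\qed
\end{enumerate}
\end{theorem}

The \define{Tits building} $T_q$ is the order complex of the poset of proper nonzero primitive subgroups of $\Z^q$. Let $cT_q$ be the cone obtained by adding $\Z^q$ to the poset. For $q=1$, the building is empty and the cone is a point.

\begin{theorem}\label{steinberg}
Let $q\ge1$.
\begin{enumerate}
\item \textup{(Solomon--Tits; see \cite{Qui73})} The homology $H_*(cT_q,T_q;\Z)$ is a free abelian group $\St_q$ concentrated in degree $q-1$.
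\item \textup{(\cite{LS76,AR79})} If $q\ge2$, the coinvariants of $\SL_q(\Z)$ on $\St_q$ vanish.\qed
\end{enumerate}
\end{theorem}

For (ii), recall from \cite{AR79} that $\St_q$ is generated by the apartment classes $[v_1,\dots,v_q]$ of bases of $\Z^q$. These form one orbit of $\SL_q(\Z)$, so they all have the same image $z$ in the coinvariants. The relation $[v_1,v_2,\dots]=[v_1,v_1+v_2,\dots]+[v_1+v_2,v_2,\dots]$ gives $z=2z$.

\section{Contractive flows}\label{sec:flows}

\noindent This section gives the elementary lemmas that we need, which are similar in spirit to \cite{EK26}. Let $K$ be a compact metrizable space and let $o\in K$. A \define{contractive flow} with \define{attractor} $o$ is a continuous action $f:\R\times K\to K$, together with a continuous function $\nu:K\to[0,\infty]$ which vanishes exactly at $o$ and satisfies
\[
\nu(f(t,p))=e^{-t}\nu(p).
\]
Its \define{basin} is $D:=\{p:\nu(p)<\infty\}$, and its \define{link} is the compact set $L:=\{p:\nu(p)=1\}$, which we assume is nonempty. We write $H_c^*$ for sheaf cohomology with compact supports. Recall that sheaf cohomology with constant coefficients agrees with singular cohomology on compact metrizable spaces having the homotopy type of a CW complex.

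\begin{lemma}\label{cone}
The basin $D$ is homeomorphic to the open cone on $L$. If $L$ has the homotopy type of a CW complex, then for every $d\ge0$ and every abelian group $G$,
\[
H^j_c(\R^d\times D;G)\cong\tilde H^{j-d-1}(L;G).
\]
\end{lemma}

\begin{proof}
The map $L\times(0,\infty)\to D\setminus\{o\}$ sending $(p,s)$ to $f(-\log s,p)$ has the continuous inverse $p\mapsto(f(\log\nu(p),p),\nu(p))$. Since $K$ is compact, the sets $\{\nu<s\}$ form a neighborhood basis of $o$. Hence the map extends to a homeomorphism from the open cone. The one-point compactification of $\R^d\times D$ is therefore a $(d+1)$-fold suspension of $L$, which gives the formula.
\end{proof}

\begin{lemma}\label{gluing}
Let $Z$ be a locally compact metrizable space with closed subsets $\varnothing=Z_0\subseteq\cdots\subseteq Z_s=Z$, and let $c\ge0$. Suppose that each $Z_\alpha\setminus Z_{\alpha-1}$ is homeomorphic to $\R^{d_\alpha}\times D_\alpha$, where $D_\alpha$ is the basin of a contractive flow. Suppose also that its link $L_\alpha$ has the homotopy type of a CW complex, and that
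\[
\tilde H_j(L_\alpha;\Z)=0\quad\text{for all }j\le c-d_\alpha-1.
\]
Then $H^j_c(Z;G)=0$ for all $j\le c$ and all abelian groups $G$.
\end{lemma}

\begin{proof}
By Lemma~\ref{cone} and the universal coefficient theorem, $H^j_c(Z_\alpha\setminus Z_{\alpha-1};G)=0$ for $j\le c$. Now induct on $\alpha$, using the exact sequences $H_c^j(Z_\alpha\setminus Z_{\alpha-1};G)\to H^j_c(Z_\alpha;G)\to H^j_c(Z_{\alpha-1};G)$.
\end{proof}

\begin{example}
On $\Ch(\R)\cong[0,\infty]$, take $f(t,s\Z)=e^ts\Z$ and $\nu(s\Z)=1/s$. The attractor is the zero subgroup, the basin is a half-open interval, and the link is the point $\Z$. Here the attractor is a boundary point of a ball, as in \cite{EK26}, and the basin has no cohomology with compact supports.
\end{example}

\section{Flows on $\Ch(V)$}\label{sec:main}

\noindent In this section we put simplicial coordinates on $\Ch(V)$, use them to construct our two flows, and prove Theorem~\ref{main}. The case $V=\R^3$ is worked out in Section~\ref{sec:example}.

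\subsection{Algebraic preliminaries}
Let $X_r(V)$ be the set of tuples $x=(\Gamma;V_0,\dots,V_r)$, where $\Gamma\in\Ch(V)$ and
\[
\Gamma^0=V_0\subseteq V_1\subseteq\cdots\subseteq V_r=\operatorname{span}(\Gamma)
\]
are subspaces such that $\Gamma\cap V_i$ spans $V_i$ for all $i$. For $1\le i\le r$, let $W_i:=V_i/V_{i-1}$, and let $\gr_i x$ be the image of $\Gamma\cap V_i$ in $W_i$. It is a full lattice in $W_i$.

For $\mathbf d=(d_0,\dots,d_r)$, let $X_{\mathbf d}$ be the subset where $\dim V_i=d_i$ for all $i$. By choosing adapted bases, we see that $\GL(V)$ acts transitively on $X_{\mathbf d}$ with closed stabilizers. We give $X_{\mathbf d}$ the topology of a homogeneous manifold, and $X_r(V)$ that of the disjoint union of the $X_{\mathbf d}$. For a weakly increasing map $\theta:\{0,\dots,r'\}\to\{0,\dots,r\}$, put
\[
\theta^*x:=\big((\Gamma\cap V_{\theta(r')})+V_{\theta(0)};\,V_{\theta(0)},\dots,V_{\theta(r')}\big).
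\]
These maps are equivariant, hence continuous, and they make $X_\bullet(V)$ a simplicial space.

Let $Y_r(V)\subseteq X_r(V)$ and $Y_{\mathbf d}\subseteq X_{\mathbf d}$ consist of those $x$ for which every $\gr_ix$ is balanced. By Lemma~\ref{extension}, $Y_\bullet(V)$ is a simplicial subspace. Both simplicial spaces are good, because each degeneracy is the inclusion of an open and closed subset. A simplex is nondegenerate if and only if all the inclusions $V_{i-1}\subseteq V_i$ are strict.

\begin{lemma}\label{compact}
Each $Y_{\mathbf d}$ is compact.
\end{lemma}

\begin{proof}
It is closed in $X_{\mathbf d}$. Given $x\in Y_{\mathbf d}$, Mahler's criterion gives bases of the lattices $\gr_ix$ whose lengths are bounded independently of $x$. Lift these to $\Gamma/V_0$ in order of increasing $i$, and reduce each lift modulo the vectors already chosen in $V_{i-1}$, so that the lifts are bounded too. Together with orthonormal bases of $V_0$ and $V_r^\perp$, they form a bounded basis of $V$ of determinant $\pm1$. Hence $Y_{\mathbf d}$ lies in the image of a compact subset of $\GL(V)$.
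\end{proof}

\subsection{Construction of the flows}
We write the standard simplex as
\[
\Delta^r=\{t:-\infty\le t_1\le\cdots\le t_r\le\infty\}.
\]
Its facets, numbered from $0$ to $r$, are $t_1=-\infty$, then $t_i=t_{i+1}$ for $0<i<r$, and finally $t_r=\infty$. The codegeneracies delete a coordinate.

Define $\Phi:X_r(V)\times\Delta^r\to\Ch(V)$ as follows. If all $t_i$ are finite, let $g_t$ act by $e^{t_i}$ on $W_i$ and by the identity on $V_0$ and $V_r^\perp$, and put $\Phi(x,t):=g_t\Gamma$. In general, if $t_{a+1},\dots,t_b$ are the finite coordinates, with $t_i=-\infty$ for $i\le a$ and $t_i=\infty$ for $i>b$, put
\[
\Phi(x,t):=\Phi\big(((\Gamma\cap V_b)+V_a;V_a,\dots,V_b),\,(t_{a+1},\dots,t_b)\big).
\]

\begin{lemma}\label{continuous}
The map $\Phi$ is continuous, and induces a map $|X_\bullet(V)|\to\Ch(V)$.
\end{lemma}

\begin{proof}
Points with finite $t$ are dense and $\Ch(V)$ is metrizable. So it suffices to show that $\Phi(x^m,t^m)\to\Phi(x,t)$ whenever $(x^m,t^m)\to(x,t)$ and each $t^m$ is finite. It is enough to prove this along a subsequence of any given subsequence. Since $\Phi$ is $O(V)$-equivariant, we may apply orthogonal maps tending to the identity and assume that every $x^m$ has the same flag $V_\bullet$ as $x$.

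Choose a basis $(v_\alpha)$ of $\Gamma/V_0$ and indices $i(\alpha)$ such that, for each $i$, the $v_\alpha$ with $i(\alpha)\le i$ span $V_i/V_0$. The lattice of $x^m$ has a basis $(v_\alpha^m)$ with the same property, where $v_\alpha^m\to v_\alpha$. Let $p_l$ be the orthogonal projection onto $W_l$. Then
\[
\Phi(x^m,t^m)=V_0+\sum_\alpha\Z\,e^{t^m_{i(\alpha)}}u_\alpha^m,\qquad\text{where}\quad u^m_\alpha:=\sum_{l\le i(\alpha)}e^{t_l^m-t^m_{i(\alpha)}}p_lv_\alpha^m.
\]
The coefficients in $u_\alpha^m$ lie in $(0,1]$, so along a subsequence we have $u^m_\alpha\to u_\alpha$ for all $\alpha$. Since $p_{i(\alpha)}u_\alpha=p_{i(\alpha)}v_\alpha$, the $u_\alpha$ with $i(\alpha)\le i$ form a basis of $V_i/V_0$. Hence there are linear automorphisms of $V$ tending to the identity which fix $V_0$ and send $u_\alpha$ to $u^m_\alpha$. By the description of $\Ch(\R)$ and the continuity of products,
\[
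\Phi(x^m,t^m)\to V_a+\sum_{a<i(\alpha)\le b}\Z\,e^{t_{i(\alpha)}}u_\alpha .
\]
For $a<i(\alpha)\le b$ we have $e^{t_{i(\alpha)}}u_\alpha=\sum_{a<l\le i(\alpha)}e^{t_l}p_lv_\alpha$, so this limit is $\Phi(x,t)$.

The map $\Phi$ is compatible with the two outer faces by definition. It is compatible with inner faces and degeneracies when $t$ is finite, and hence always by continuity.
\end{proof}

\begin{proposition}\label{homeomorphism}
The map $\Phi$ restricts to a homeomorphism $|Y_\bullet(V)|\to\Ch(V)$.
\end{proposition}

\begin{proof}
Each point of $|Y_\bullet(V)|$ has a unique representative $(x,t)$ in which $x$ is nondegenerate and $t$ is finite and strictly increasing. The group $\Gamma'=\Phi(x,t)$ has identity component $V_0$. The chain of subgroups $(\Gamma'\cap V_i)/V_0$ has quotients $e^{t_i}\gr_ix$, which are semistable of slope $t_i$. So it is the chain of Theorem~\ref{HN} for $\Gamma'/V_0$, and $\Gamma'$ determines $V_\bullet$, $t$ and $x$. Conversely, given any $\Gamma'$, Theorem~\ref{HN} provides a flag $V_\bullet$ and slopes $t$, and then $(g_t^{-1}\Gamma';V_\bullet)$ lies in $Y_r(V)$. Thus $\Phi$ is bijective.

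Nondegenerate simplices have $r\le\dim V$, so $|Y_\bullet(V)|$ is compact by Lemma~\ref{compact}. A continuous bijection from a compact space to a Hausdorff space is a homeomorphism.
\end{proof}

For $(x,t)\in Y_r(V)\times\Delta^r$, consider the self-adjoint operator which acts by $-1$ on $V_0$, by $\tanh t_i$ on $W_i$, and by $1$ on $V_r^\perp$. It is continuous in $(x,t)$ and compatible with faces and degeneracies. By Proposition~\ref{homeomorphism}, it defines a continuous $O(V)$-equivariant map
\begin{equation}\label{operator}
\Gamma\mapsto A(\Gamma)
\end{equation}
from $\Ch(V)$ to the self-adjoint operators with spectrum in $[-1,1]$. Note that $\Gamma^0$ is the $(-1)$-eigenspace of $A(\Gamma)$.

We can now define the first flow. Suppose that $V\ne0$. Let $\mu(\Gamma)\in[-\infty,\infty]$ be such that $\tanh\mu(\Gamma)$ is the least eigenvalue of $A(\Gamma)$. Thus $\mu(\Gamma)$ is $-\infty$ if $\Gamma$ is not discrete, is $\infty$ if $\Gamma=0$, and is the least slope in Theorem~\ref{HN} otherwise. Therefore
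\[
f(t,\Gamma):=e^t\Gamma,\qquad\nu(\Gamma):=e^{-\mu(\Gamma)}
\]
is a contractive flow on $\Ch(V)$ whose attractor is the zero subgroup. Its basin $D(V)$ is the set of all lattices in $V$. We denote its link by $L(V)$.

The second flow contracts all slopes to zero.

\begin{proposition}\label{retract}
Each $Y_{\mathbf d}$ is a deformation retract of $X_{\mathbf d}$. Consequently the inclusion $\Ch(V)\cong|Y_\bullet(V)|\to|X_\bullet(V)|$ is a homotopy equivalence, and $\Ch(V)$ has the homotopy type of a CW complex.
\end{proposition}

\begin{proof}
If $\Lambda$ is a full lattice, the spectrum of $A(\Lambda)$ lies in $(-1,1)$, so $S(\Lambda):=\tanh^{-1}A(\Lambda)$ is defined and continuous in $\Lambda$. It acts on each quotient in Theorem~\ref{HN} by the slope of that quotient. Hence $e^{-S(\Lambda)}\Lambda$ is balanced by Lemma~\ref{extension}, and $S(\Lambda)=0$ if $\Lambda$ is already balanced.

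For $x\in X_{\mathbf d}$, let $S_x$ act by $S(\gr_ix)$ on $W_i$ and by $0$ on $V_0$ and $V_r^\perp$. This is continuous in $x$, as we see by locally moving the flag to a fixed one with orthogonal maps. The homotopy
\[
(\tau,x)\mapsto e^{-\tau S_x}x\qquad(0\le\tau\le1)
\]
fixes $Y_{\mathbf d}$ pointwise. It preserves the flag of $x$ and replaces $\gr_ix$ by $e^{-\tau S(\gr_ix)}\gr_ix$, so it ends in $Y_{\mathbf d}$. The remaining statements follow from Theorem~\ref{segal}(i) and (ii), since each $X_r(V)$ is a disjoint union of manifolds.
\end{proof}

\subsection{Local topology at the attractor}
Let $P_r(V)\subseteq X_{r+1}(V)$ be the union of those $X_{\mathbf d}$ with $d_0=0$ and $d_1>0$. Its points are the chains $\Lambda_0\subseteq\cdots\subseteq\Lambda_r$ of nonzero lattices in $V$, each primitive in the next. So $P_\bullet(V)$ is the nerve of a topological poset, and it is good.

\begin{lemma}\label{link_model}
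The link $L(V)$ is homotopy equivalent to $|P_\bullet(V)|$, and hence to a CW complex.
\end{lemma}

\begin{proof}
Identify $\Delta^r$ with $\{0=t_1\le t_2\le\cdots\le t_{r+1}\le\infty\}\subseteq\Delta^{r+1}$. Then $\Phi$ induces a continuous map from the realization of $P_\bullet(V)\cap Y_{\bullet+1}(V)$ to $L(V)$. As in Proposition~\ref{homeomorphism}, this map is bijective by Theorem~\ref{HN} and its source is compact, so it is a homeomorphism. Now apply Proposition~\ref{retract} and Theorem~\ref{segal}(i) and (ii).
\end{proof}

\begin{proposition}\label{link_acyclic}
Let $k\ge1$. Then $\tilde H_j(L(\R^k);\Z)=0$ whenever $j\le k-2$ or $j\le2$.
\end{proposition}

\begin{proof}
Write $P^k:=|P_\bullet(\R^k)|$, and let $e$ be the last basis vector of $\R^{k+1}$. The inclusions $\Lambda\subseteq\Lambda\oplus\Z e\supseteq\Z e$ are primitive and continuous in $\Lambda$, so the inclusion $P^k\to P^{k+1}$ is null-homotopic. Therefore the boundary map
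\begin{equation}\label{boundary}
H_{j+1}(P^{k+1},P^k)\to\tilde H_j(P^k)
\end{equation}
is surjective for all $j$.

For $0\le q\le k+1$, let $N_q\subseteq P^{k+1}$ be the union of $P^k$ and the part formed by chains of lattices of rank at most $q$. Thus $N_0=P^k$ and $N_{k+1}=P^{k+1}$. Let $\Emb_q^k$ be the space of injective linear maps $\R^q\to\R^k$, and let $M_q^k:=\Emb^k_q/\GL_q(\Z)$ be the manifold of lattices of rank $q$ in $\R^k$. The chains whose largest member has rank $q$ form a bundle over $M_q^k$ with fiber $cT_q$, attached along the subbundle with fiber $T_q$. By excision and Theorem~\ref{steinberg}(i),
\begin{equation}\label{graded}
H_j(N_q,N_{q-1})\cong H_{j-q+1}(M_q^{k+1},M^k_q;\St_q)\qquad(1\le q\le k+1),
\end{equation}
where $\St_q$ is regarded as a local system.

The space $\Emb^k_q$ is homotopy equivalent to a Stiefel manifold, so it is $(k-q-1)$-connected for $q\le k$. It is empty for $q=k+1$. In both cases $H_b(\Emb_q^{k+1},\Emb_q^k)=0$ for $b\le k-q$. By the spectral sequence of the covering $\Emb_q^{k+1}\to M_q^{k+1}$, the group \eqref{graded} vanishes for $j\le k-1$. Hence $H_j(P^{k+1},P^k)=0$ for $j\le k-1$. By \eqref{boundary} and Lemma~\ref{link_model}, this proves the claim for $j\le k-2$.

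It remains to treat $j\le2$ for $k\le3$. The link $L(\R)$ is a point. By Theorem~\ref{known} and Lemma~\ref{cone}, the open cone on $L(\R^2)$ is a $4$-manifold, so $L(\R^2)$ has the homology of $S^3$.

Finally let $k=3$, where only $H_2(P^3)$ is left. For $j=k$, the same spectral sequence identifies \eqref{graded} with the coinvariants of $\GL_q(\Z)$ on
\[
H_{k-q+1}(\Emb_q^{k+1},\Emb_q^k)\otimes\St_q.
\]
The subgroup $\SL_q(\Z)$ acts trivially on the first factor, because it lies in the connected group $\SL_q(\R)$. So by Theorem~\ref{steinberg}(ii), these coinvariants vanish for $q\ge2$. It follows that $H_3(M_1^4,M_1^3)\cong H_3(N_1,N_0)$ surjects onto $H_3(P^4,P^3)$. By \eqref{boundary}, the group $H_2(P^3)$ is then a quotient of $H_2(M_1^3)$. But $M_1^3\simeq\R P^2$, and $H_2(\R P^2;\Z)=0$.
\end{proof}

We now pass from the attractors to the whole space. Let $\sigma:\Ch(\R^n)\to\Ch(\R^{n+1})$ be the embedding $\Gamma\mapsto\Gamma\times\R$. It is homotopic to $\Gamma\mapsto\Gamma\times\{0\}$ through the maps $\Gamma\mapsto\Gamma\times s\Z$.

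\begin{proposition}\label{stability}
For all $n\ge1$, the space $\Ch(\R^n)$ is $3$-connected and $\sigma$ is $n$-connected.
\end{proposition}

\begin{proof}
For $\Gamma\in\Ch(\R^n)$, put $U(\Gamma):=(\Gamma^0)^\perp$. By the continuity of \eqref{operator}, the sets $\{\dim U\le k\}$ are closed, and $U$ is continuous on $\{\dim U=k\}$. On this set $U$ is an $O(n)$-equivariant map onto $\Gr(k,n)$, and so it is a fiber bundle. The fiber over $U$ is $\{U^\perp+\Lambda:\Lambda\in D(U)\}\cong D(\R^k)$. Thus for $k\ge1$, the preimage of a $d$-dimensional Schubert cell is homeomorphic to $\R^d\times D(\R^k)$. For $k=0$ we get the single point $\R^n$. If we order the cells first by $k$ and then by $d$, the union of the preimages of any initial segment is closed.

Apply Lemma~\ref{gluing} to $\Ch(\R^n)\setminus\{\R^n\}$ with $c=3$. Its hypothesis holds by Proposition~\ref{link_acyclic}, since $c-d-1\le2$. We get $\tilde H^j(\Ch(\R^n);G)=0$ for $j\le3$ and all $G$. Taking $G=\Q/\Z$ shows that the reduced integral homology vanishes in these degrees. By Theorem~\ref{known} and the Hurewicz theorem, $\Ch(\R^n)$ is $3$-connected.

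The image of $\sigma$ is $\{\Gamma:U(\Gamma)\subseteq\R^n\}$. Its complement in $\Ch(\R^{n+1})$ is the union of the preimages of the Schubert cells in $\Gr(k,n+1)\setminus\Gr(k,n)$, for $1\le k\le n+1$. These cells have dimension $d\ge n+1-k$, so $n-d-1\le k-2$. By Proposition~\ref{link_acyclic}, Lemma~\ref{gluing} applies to the complement with $c=n$. Hence for all $G$, the map $\sigma^*$ is bijective on $H^j(-;G)$ for $j<n$ and injective for $j=n$. Taking $G=\Q/\Z$ again, the integral homology of the mapping cone of $\sigma$ vanishes in positive degrees up to $n$. Both spaces are simply connected, so $\sigma$ is $n$-connected by Whitehead's theorem.
\end{proof}

\subsection{The limit as \texorpdfstring{$n\to\infty$}{n tends to infinity}}
For $a\ge1$, let $V^{(a)}:=\R^{2a}$, and write $V^{(a+1)}=V^{(a)}\oplus\R e_-\oplus\R e_+$. We \define{stabilize} a subgroup or subspace of $V^{(a)}$ by adding $\R e_-$ to it. This defines simplicial maps on $X_\bullet$ and $Y_\bullet$ which commute with $\Phi$. Let $\Ch^\infty$ be the mapping telescope of the maps $\Ch(V^{(a)})\to\Ch(V^{(a+1)})$, each of which is homotopic to $\sigma\circ\sigma$.

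\begin{proposition}\label{stable}
The space $\Ch^\infty$ is weakly equivalent to $\Fib$.
\end{proposition}

\begin{proof}
Let $R$ be $\Z$ or $\R$. For $\lambda\in\mathcal S_r(R)$, let $\Fr(\lambda;V)$ be the space of triples $(V_0,V_r,\varphi)$, where $V_0\subseteq V_r\subseteq V$ are subspaces and $\varphi:\lambda_{0r}\otimes_R\R\to V_r/V_0$ is a linear isomorphism. It is a disjoint union of homogeneous spaces of $\GL(V)$, indexed by $\dim V_0$. Such a triple determines subspaces $V_i$ with $V_i/V_0=\varphi(\lambda_{0i}\otimes\R)$, and isomorphisms $\lambda_{ij}\otimes\R\cong V_j/V_i$. Hence each simplicial operator $\theta$ induces a map $\Fr(\lambda;V)\to\Fr(\theta^*\lambda;V)$.

Let $Z_r(R;V)$ be the classifying space of the topological groupoid whose objects are the pairs $(\lambda,y)$ with $y\in\Fr(\lambda;V)$, and whose morphisms are induced by those of $\mathcal S_r(R)$. This is a simplicial space over $B\mathcal S_\bullet(R)$. Let $\Fr^\infty(\lambda)$ and $Z^\infty_\bullet(R)$ be the telescopes over the spaces $V^{(a)}$. We have a commutative square
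\begin{equation}\label{square}
\begin{array}{ccc}
\|Z^\infty_\bullet(\Z)\|&\longrightarrow&\|Z^\infty_\bullet(\R)\|\\[2pt]
\big\downarrow&&\big\downarrow\\[2pt]
\BK(\Z)&\longrightarrow&\BK(\R).
\end{array}
\end{equation}
We identify its upper corners, and then show that it is homotopy cartesian.

First let $R=\Z$. Send $(\lambda,y)$ to $(\Gamma;V_0,\dots,V_r)$, where $\Gamma/V_0=\varphi(\lambda_{0r})$. This is constant along morphisms, so it defines a simplicial map $Z_\bullet(\Z;V)\to X_\bullet(V)$. For fixed $\lambda$, the map $\Fr(\lambda;V)\to X_r(V)$ is a principal $\Aut(\lambda)$-bundle over the union of those $X_{\mathbf d}$ with $d_i-d_{i-1}=\operatorname{rank}\lambda_{i-1,i}$ for all $i$. These ranks classify $\lambda$ up to isomorphism, so $Z_r(\Z;V)\to X_r(V)$ is a weak equivalence. All of this commutes with stabilization, and realization commutes with telescopes. By Theorem~\ref{segal} and Proposition~\ref{retract}, the upper left corner of \eqref{square} is weakly equivalent to $\Ch^\infty$.

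Now let $R=\R$. The same argument gives a levelwise weak equivalence from $Z_\bullet(\R;V)$ to the simplicial space of flags $V_0\subseteq\cdots\subseteq V_r$ in $V$. This is the nerve of a topological poset with least element $0$, so its realization is contractible. Hence the upper right corner of \eqref{square} is weakly contractible.

Next we claim that the two maps $\Fr^\infty(\lambda)\to\Fr^\infty(0)$ given by $y\mapsto V_0$ and by $y\mapsto V_r$ are weak equivalences. Let $q$ be the rank of $\lambda_{0r}$. The integer $j=\dim V_0-a$ is unchanged by stabilization. For fixed $j$ and large $a$, the map $y\mapsto V_0$ is a bundle over $\Gr(a+j,2a)$ whose fiber is the space of injections $\R^q\to\R^{a-j}$. The map $y\mapsto V_r$ is a bundle over $\Gr(a+j+q,2a)$ whose fiber is the space of surjections $\R^{a+j+q}\to\R^q$. The connectivity of both fibers tends to infinity with $a$, which proves the claim.

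It follows that every face map $\Fr^\infty(\lambda)\to\Fr^\infty(\theta^*\lambda)$ is a weak equivalence. Indeed, the inner faces are the identity, the first face commutes with $y\mapsto V_r$, and the last commutes with $y\mapsto V_0$.

The groupoid $\mathcal S_r(R)$ acts on the spaces $\Fr^\infty(\lambda)$ by homeomorphisms. So by Theorem~\ref{segal}(iii) applied to nerves, the homotopy fiber of $Z^\infty_r(R)\to B\mathcal S_r(R)$ over $\lambda$ is $\Fr^\infty(\lambda)$. By the previous paragraph we may apply Theorem~\ref{segal}(iii) once more, now to $Z_\bullet^\infty(R)\to B\mathcal S_\bullet(R)$. It shows that both vertical maps in \eqref{square} have homotopy fiber $\Fr^\infty(0)$ over the base point, and that the induced map between these fibers is a weak equivalence. Since $\BK(\Z)$ is connected, the square is homotopy cartesian. Its upper right corner is weakly contractible, so its upper left corner is weakly equivalent to the homotopy fiber $\Fib$ of the bottom map.
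\end{proof}

\subsection{Proof of Theorem~\ref{main} and Corollary~\ref{explicit}}\label{sec:proof}
By Proposition~\ref{stability}, the space $\Ch(\R^n)$ is $3$-connected, and the map $\Ch(\R^n)\to\Ch^\infty$ obtained by stabilizing is $n$-connected. By Proposition~\ref{stable}, a chain of weak equivalences joins $\Ch^\infty$ to $\Fib$. Since $\Ch(\R^n)$ has the homotopy type of a CW complex (Proposition~\ref{retract}), we obtain an $n$-connected map $\Ch(\R^n)\to\Fib$. This proves Theorem~\ref{main}.\qed

\medskip
For Corollary~\ref{explicit}, consider the map $K_i(\Z)\to\pi_i(BO)$ for $i>0$. If $i\equiv0\pmod4$, it is zero, because its source is finite by Theorem~\ref{Kfacts}(i) and its target is $\Z$. If $i\equiv1,2\pmod8$, it is onto $\Z/2$ by Theorem~\ref{Kfacts}(ii). Otherwise its target is zero. Substituting this into \eqref{les} computes $\pi_i(\Fib)$, and Theorem~\ref{main} then gives part (i).

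The space $\Fib$ is $3$-connected by Theorem~\ref{main}. By the computation just made and Theorem~\ref{Kfacts}(i), each $\pi_i(\Fib)$ is finitely generated, of rank $1$ for even $i\ge4$ and of rank $0$ otherwise. So the Sullivan minimal model of $\Fib$ has one generator in each even degree $\ge4$ and no others. Its differential is zero for reasons of parity. This gives part (ii).

Finally, part (i) gives $\pi_{4m+1}(\Ch(\R^{4m+2}))\cong K_{4m}(\Z)$, so part (iii) follows from Theorem~\ref{Kfacts}(iii).\qed

\subsection{Example: \texorpdfstring{$\R^3$}{R3}}\label{sec:example}
We compute $H^*(\Ch(\R^3);\Q)$ from the basins used in the proof of Proposition~\ref{stability}. All coefficients below are rational.

The set $\{\dim U=0\}$ is a point, and $\{\dim U=1\}$ has no cohomology with compact supports because $L(\R)$ is a point. The set $\{\dim U=2\}$ is a bundle over $\R P^2$ with fiber the $4$-manifold $D(\R^2)$, whose only cohomology with compact supports is its orientation class. A reflection of $\R^2$ preserves this class, since it acts on $2\times2$ matrices with Jacobian $1$. So this set contributes one class, in degree $4$.

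It remains to treat $D(\R^3)$, which we filter by rank.
\begin{itemize}[itemsep=2pt]
\item The lattices of rank at most $1$ form an open cone on $\R P^2$, which contributes nothing.
\item The $6$-manifold $M_2^3=\Emb_2^3/\GL_2(\Z)$ has orientation character $\det$. The group $\GL_2(\Z)$ acts trivially on the homology of $\Emb^3_2\simeq SO(3)$, and $H_*(\GL_2(\Z);\det)=0$ because $\SL_2(\Z)$ is rationally acyclic. By Poincar\'e duality, $M_2^3$ contributes nothing.
\item The group $\SL_3(\Z)$ is rationally acyclic \cite{Sou78}. So the orientable $9$-manifold $M_3^3=\GL_3^+(\R)/\SL_3(\Z)$ has the homology of $SO(3)$, and it contributes one class in each of the degrees $6$ and $9$.
\end{itemize}
No two of the degrees $0,4,6,9$ are consecutive, so nothing cancels, and
\[
\sum_j\dim H^j(\Ch(\R^3);\Q)\,z^j=1+z^4+z^6+z^9.
\]
In particular, $\Ch(\R^3)$ is not homotopy equivalent to a closed manifold. We also see that the connectivity in Theorem~\ref{main} is optimal for every $n\ge2$. Indeed, $\pi_4(\Ch(\R^n))$ is infinite for $n=2$ by Theorem~\ref{known}, for $n=3$ by this computation and the Hurewicz theorem, and for $n\ge4$ because it surjects onto $\pi_4(\Fib)$.

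\end{document}
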